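\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}

\numberwithin{equation}{section}
\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\breve{\mathbb{Z}}_p}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
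\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}

\title{Zilber--Pink for curves in $Y(1)^n$: \\ Large fields of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for curves in $Y(1)^4$ over $\Qbar$ with nonconstant coordinates, except possibly when the field of moduli of the curve up to isogeny has Galois group of exponent dividing $24$. In particular, the conjecture holds whenever this field is not solvable. We deduce a corresponding theorem in $Y(1)^n$ for every $n \geq 4$. No condition is placed on the degrees of the coordinates or on the boundary. The case of curves defined over $\Q$ remains open.

The new argument is local and uses no height bounds. For every curve as above and every large prime $p$, we show that the points with two disjoint pairs of isogenous coordinates have bounded degree over $\Q_p$. Ramified points are controlled by counting zeros of $p$-adic period relations.
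\end{abstract}

\maketitle
\tableofcontents

\part*{Preliminary}

\section{Introduction}

Andr\'e \cite{And98} proved that an irreducible plane curve through infinitely many pairs of singular moduli is either modular or parallel to an axis. Pila \cite{Pil11} established the corresponding Andr\'e--Oort statement for all subvarieties of a product of modular curves. Zilber \cite{Zil02} and Pink \cite{Pin05} proposed a wider principle, in which special points are replaced by all special subvarieties too small to meet the given variety for dimension reasons. This is the \emph{Zilber--Pink conjecture}. In products of modular curves it is open even for curves. The case of three factors was recently completed by Papas \cite{Pap26}, and the problem for curves is now concentrated in the case of four factors.

This paper is about that case. We prove the conjecture for curves whose field of moduli is large in a Galois-theoretic sense. We do not prove it for all curves. The global theorems are stated in Section \ref{ssec:results}, and the remaining difficulty is described in Remark \ref{rem:limits}.

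\subsection{Special subvarieties}
Identify $Y(1)$ with the affine $j$-line. We write $\Phi_M$ for the $M$-th modular polynomial, which is monic up to sign in each variable. Two elements $j,j'$ of a field of characteristic $0$ are \emph{isogenous} if $\Phi_M(j,j')=0$ for some $M \geq 1$. A \emph{special subvariety} of $Y(1)^n$ is an irreducible component of a locus defined by equations $\Phi_M(x_a,x_b)=0$ and equations $x_a=j$ with $j$ a singular modulus.

We call an irreducible closed curve $C \subseteq Y(1)^n$ \emph{nondegenerate} if its coordinates are nonconstant and pairwise non-isogenous in its function field. Such a curve lies in no proper special subvariety.

\subsection{Zilber--Pink for curves}
\begin{conjecture*}[Zilber--Pink, curves in $Y(1)^n$]
An irreducible curve in $Y(1)^n$ which lies in no proper special subvariety has only finitely many points on special subvarieties of codimension at least $2$.
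\end{conjecture*}

Such a point satisfies two independent conditions. If they involve at most three coordinates, finiteness follows by projection from \cite[Theorem 1.1]{Pap26}, which is the conjecture for $n=3$. Otherwise the conditions are isogenies between two disjoint pairs of coordinates. We therefore call a point $(x_1,x_2,x_3,x_4) \in Y(1)^4(\Qbar)$ \emph{doubly isogenous} if $x_1$ is isogenous to $x_2$ and $x_3$ is isogenous to $x_4$. The degrees of the two isogenies are unrestricted.

\subsection{Global results}\label{ssec:results}
Two irreducible curves $C,C' \subseteq Y(1)^n$ over $\Qbar$ are \emph{isogenous} if the set
\[
\{(x,x') \in C \times C' : \Phi_{M_a}(x_a,x'_a)=0 \text{ for } 1 \leq a \leq n\}
\]
is infinite for some $M_1,\ldots,M_n \geq 1$. This is an equivalence relation, compatible with the action of $\Gal(\Qbar/\Q)$. The stabilizer of the class of $C$ fixes a number field $K_C$, the \emph{field of moduli up to isogeny}. It is contained in every field of definition of $C$. We write $G_C$ for the Galois group of the normal closure of $K_C/\Q$. For $I \subseteq \{1,\ldots,n\}$, we write $C_I$ for the closure of the projection of $C$ to $Y(1)^I$.

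\begin{theoremLetter}[Zilber--Pink, large field of moduli]\label{thm:A}
Let $n \geq 4$, and let $C \subseteq Y(1)^n$ be a nondegenerate curve over $\Qbar$.
\begin{enumerate}
\item Suppose $n=4$ and the exponent of $G_C$ does not divide $24$. Then $C$ has only finitely many doubly isogenous points.
\item Suppose that, for every $I$ with $|I|=4$, the exponent of $G_{C_I}$ does not divide $24$. Then $C$ has only finitely many points on special subvarieties of codimension at least $2$.
\end{enumerate}
\end{theoremLetter}

A finite group satisfies the hypothesis as soon as its order has a prime factor $\geq 5$. By Burnside's theorem, this includes all nonsolvable groups. Only part (2) relies on \cite{Pap26}.

\begin{example}\label{ex:family}
Let $X_0$ be a smooth projective geometrically connected curve over $\Q$, of any genus. Let $f_1,\ldots,f_n \in \Q(X_0)$ be nonconstant functions, no two with a common pole. Let $K$ be a number field whose normal closure has Galois group of exponent not dividing $24$, for instance any quintic field.

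Choose a prime $\ell$ which splits completely in $K$, and above which $f_b(P)$ is integral whenever $P$ is a pole of $f_a$ with $a \neq b$. Let $c \in K$ be non-integral at exactly one prime above $\ell$. Then Theorem \ref{thm:A}(2) applies to the curve parameterized by $(f_1+c,\ldots,f_n+c)$. We verify this in Section \ref{sec:global}.
\end{example}

Our second theorem has no hypothesis on the field of moduli.

\begin{theoremLetter}[Bounded local degrees]\label{thm:B}
Let $C \subseteq Y(1)^4$ be a nondegenerate curve over $\Qbar$. There is an integer $B$, depending only on $C$, with the following property. For every sufficiently large prime $p$, all but finitely many doubly isogenous points $x \in C(\Qbar)$ satisfy
\[
[\Q(x)_v:\Q_p] \leq B \qquad \text{for all places } v \mid p .
\]
\end{theoremLetter}

The finite exceptional set may depend on $p$.

\subsection{Previous work}
Over $\Qbar$, the usual approach combines point counting with lower bounds for Galois orbits \cite{HP12,HP16}, and obtains the latter from height bounds. Habegger and Pila \cite{HP12} treated \emph{asymmetric} curves, for which the degrees of the coordinates are essentially distinct. Daw and Orr \cite{DO} used $G$-functions to treat curves whose closure contains $(\infty,\ldots,\infty)$. Further cases appear in \cite{DOP}, and we refer to \cite[\S1]{Pap26} for a survey. The proof for $n=3$ in \cite{Pap26} uses an interpolation theorem developed for $\mc{A}_2$ in \cite{OAI}, and it relies on the two isogenies having a common source. If the $f_a$ in Example \ref{ex:family} have equal degrees, the resulting curve is not asymmetric and its closure misses $(\infty,\ldots,\infty)$.

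A second group of results assumes that the variety is \emph{not} defined over $\Qbar$; see \cite{Pil17,PS21,AEF}. In particular, the conjecture holds for every curve in $Y(1)^4$ which is not defined over $\Qbar$ \cite{Gen26}. Theorem \ref{thm:A} is an arithmetic counterpart, in which a Frobenius element takes over the role of a derivation of the base field.

Several ideas in our proof come from earlier $p$-adic work. The cross-ratios of Frobenius translates of a Hodge line are isogeny invariants of the kind studied in Buium's theory of differential modular forms \cite{Bui00,BP}. Lawrence and Venkatesh \cite{LV20} play a large residue degree against the fixed dimension of a Frobenius centralizer. Treating ramified points separately, through Newton polygons, goes back to Coleman \cite{Col87}; see \cite{Dog,DP} for applications to unlikely intersections in tori and abelian varieties. Our use of divided derivatives at a generic point follows Dwork and Robba \cite{DR80}. The functional transcendence input is the Ax--Schanuel theorem of Pila and Tsimerman \cite{PT16}.

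\subsection{Local main theorem}
Theorem \ref{thm:A}(1) follows by the Chebotarev density theorem from a statement at one prime.

\begin{theorem*}[Local version of Theorem \ref{thm:A}]
Let $C \subseteq Y(1)^4$ be a nondegenerate curve over $\Qbar$ with infinitely many doubly isogenous points. If $p$ is sufficiently large and $\sigma \in \Gal(\Qbar/\Q)$ is any Frobenius element at $p$, then $\sigma^{24}C$ is isogenous to $C$.
\end{theorem*}

The precise formulation, which also contains Theorem \ref{thm:B}, is Theorem \ref{thm:local}.

\subsection{Strategy}
Let $E$ be an elliptic curve over $\Qbar_p$ with good reduction. Crystalline cohomology transports the Hodge lines of the local Galois conjugates of $E$ into $H^1_{\mathrm{dR}}(E)$. Thus $k$ conjugates give $k$ points on a projective line. Isogenous curves give projectively equivalent configurations, whatever the degree of the isogeny.

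\begin{example}
Consider doubly isogenous points $s \in C$ which are unramified and have good reduction at $p$. The tuple $(s,\sigma s,\ldots,\sigma^{k-1}s)$ lies in a fixed affinoid of dimension $k$. Each of the two isogenies imposes $k-3$ equalities of cross-ratios. For $k=6$, we have six analytic equations in six variables. If there are infinitely many solutions, Ax--Schanuel produces a modular relation of fixed degree between coordinates of two of the conjugates.
\end{example}

We record all such relations in a graph, whose rank is bounded in Proposition \ref{prop:rank}. The number $24$ comes from the automorphisms of graphs of small rank.

Highly ramified points need another argument, since their conjugates need not stay in a fixed affinoid. Suppose a parameter on the residue disc has small valuation $\rho$ at $s$. Then $s$ has at least $1/\rho$ conjugates, and all are zeros of one period relation. We show that this relation has only $O(1/\rho)$ zeros of valuation $\geq \rho$, and that each conjugate has many zeros close to it. The conjugates must therefore cluster (Proposition \ref{prop:clusters}). A cluster does lie in a fixed affinoid, so the previous argument applies to it.

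\begin{remark}\label{rem:limits}
Any two triples of distinct points on a line are projectively equivalent. Cross-ratios therefore give no constraint on points of very small local degree. If $C$ is defined over $\Q$, we cannot exclude an infinite sequence of doubly isogenous points whose local degrees are eventually small at each fixed prime. By Theorem \ref{thm:B}, any counterexample to the conjecture must behave in this way. We do not claim that $24$ is the best constant for the method.
\end{remark}

\subsection{Outline}
Section \ref{sec:conventions} fixes notation and constructs a rational function invariant under isogenies of curves. In Part \ref{part:periods} ``Local periods'', we compare conjugate Hodge lines and prove the clustering statement. In Part \ref{part:main} ``Main theorems'', we pass to a limit along a sequence of doubly isogenous points, prove the local theorem, and deduce the global results.

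\section{Conventions on curves and periods}\label{sec:conventions}

\subsection{Periods and Ax--Schanuel}
Let $Y=\Spec \Z[1/2,\lambda,1/(\lambda(1-\lambda))]$, with its Legendre curve $E_\lambda \colon y^2=x(x-1)(x-\lambda)$. Let $\mc{H}$ be the relative first de Rham cohomology, with Gauss--Manin connection $\nabla$ and horizontal alternating pairing $\langle-,-\rangle$. The class $\omega=dx/y$ spans the Hodge line. The classes $\omega$ and $\nabla_{d/d\lambda}\omega$ form a basis of $\mc{H}$ (Kodaira--Spencer).

Let $k$ be an algebraically closed field of characteristic $0$, let $R=k[[x_1,\ldots,x_r]]$, and let $\lambda \in Y(R)$ be nonconstant. Write $\omega=uh+u'h'$ in a horizontal basis $h,h'$ of $\lambda^*\mc{H}$. We call $z=u'/u \in \Frac R$ a \emph{period} of $j=j(\lambda)$. It is nonconstant and well defined up to $\PGL_2(k)$. For $k=\C$, it is a M\"obius transform of the usual coordinate on the upper half-plane.

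An isogeny induces a horizontal isomorphism respecting Hodge lines. Hence periods of isogenous elements differ by an element of $\PGL_2(k)$. In one variable $t$, the Schwarzian derivative of a period is
\begin{equation}\label{eq:schwarzian}
\{z,t\}=\{j,t\}+\frac{j^2-1968j+2654208}{2j^2(j-1728)^2}\Bigl(\frac{dj}{dt}\Bigr)^2 .
\end{equation}

\begin{theorem}[Pila--Tsimerman]\label{thm:AS}
Let $j_1,\ldots,j_N \in R$ be as above and pairwise non-isogenous, with $N \geq 1$. If $z_1,\ldots,z_N$ are periods of them, then
\[
\trdeg_k k(z_1,\ldots,z_N,j_1,\ldots,j_N) \geq N+1 .
\]
\end{theorem}

This follows from \cite[Theorem 1.3]{PT16}, applied to the differential field $\Frac R$. That theorem gives transcendence degree at least $3N+1$ after adjoining the $2N$ elements $dj_i/dz_i$ and $d^2j_i/dz_i^2$.

\subsection{An isogeny invariant}
From here until Section \ref{sec:global}, fix a nondegenerate curve $C \subseteq Y(1)^4$ over $\Qbar$. Take the union of its Galois conjugates, form the reduced preimage in $Y_\Q^4$, and let $S$ be the normalization. This is a smooth curve over $\Q$, in general geometrically disconnected. Let $X$ be its smooth compactification.

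The functions $\lambda_a$ and $j_a=j(\lambda_a)$, for $1 \leq a \leq 4$, are nonconstant on every geometric component of $X$. The set $X \setminus S$ consists of the poles of the $j_a$. We write $\mc{D} \subseteq S(\Qbar)$ for the set of points with doubly isogenous image. It is stable under $\Gal(\Qbar/\Q)$.

Let $z_a$ be a local period of $j_a$, and let $t$ be a local coordinate. By \eqref{eq:schwarzian} and the chain rule for Schwarzians,
\[
Q_{ab} \coloneqq (\{z_b,t\}-\{z_a,t\})\,dt^2
\]
is a rational quadratic differential on $X$, independent of $t$.

\begin{lemma}\label{lem:invariant}
\hfill
\begin{enumerate}
\item For $a \neq b$, the differential $Q_{ab}$ is nonzero on every geometric component of $X$.
\item There are a finite morphism $\Theta \colon X \to \mathbb{P}^1_\Q$ and an integer $M_0 \geq 1$ with the following property. Given $M_1,M_2 \geq 1$, let
\[
Z=\{(x,x') \in S(\Qbar)^2 : \Phi_{M_a}(j_a(x),j_a(x'))=0 \text{ for } a=1,2\}.
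\]
Then $\Theta(x)=\Theta(x')$ for all but finitely many $(x,x') \in Z$. If $Z$ is infinite, then $M_1 \mid M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $z_b$ is locally a M\"obius transform of $z_a$. Then $\C(z_a,z_b,j_a,j_b)$ has transcendence degree at most $2$, contradicting Theorem \ref{thm:AS}.

(2) Write $Q_{12}=h\,dt^2=dw^2$ locally, and set
\[
\Theta \coloneqq \{z_1,w\}=\frac1h\Bigl(\{z_1,t\}-\frac{h''}{2h}+\frac{5h'^2}{8h^2}\Bigr).
\]
This is a rational function on $X$, defined over $\Q$ and independent of $t$. Suppose it is constant on some component. Then $z_1$ is a M\"obius transform of $w$ or of $e^{\mu w}$ for some constant $\mu$. Analytic continuation changes $w$ to $\pm w+b$ with $b \in \C$, so $z_1$ has solvable monodromy. But this monodromy group is conjugate to a finite index subgroup of $\mathrm{PSL}_2(\Z)$. Hence $\Theta$ is finite.

Let $T$ be a one-dimensional component of $Z$. Both projections $T \to S$ are nonconstant. For $a=1,2$, the two pullbacks of $z_a$ to $T$ differ by a M\"obius transformation. So the two pullbacks of $Q_{12}$ agree, and therefore so do those of $\Theta$. Thus $T$ is one of the finitely many components of the curve $\Theta(x)=\Theta(x')$. Each such component determines at most one $M_1$, since a nonconstant $j$-invariant has no complex multiplication. Take $M_0$ to be the product of these integers.
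\end{proof}

We set
\begin{equation}\label{eq:B}
B \coloneqq 60 \deg \Theta,
\end{equation}
where the degree is summed over all geometric components.

\subsection{Admissible primes}
\begin{definition}
A prime $p \geq 5$ with $p \nmid M_0$ is \emph{admissible} if $X$ has a smooth projective model $\mc{X}$ over $\Z_p$ such that:
\begin{enumerate}
\item each $\lambda_a$ extends to a finite morphism $\mc{X} \to \mathbb{P}^1_{\Z_p}$, \'etale at the generic points of the special fiber;
\item the closure of $X \setminus S$ is \'etale over $\Z_p$;
\item $Q_{12}$ generates $(\Omega^1_{\mc{X}/\Z_p})^{\otimes 2}$ at the generic points of the special fiber.
\end{enumerate}
\end{definition}

All but finitely many primes are admissible, by spreading out and Lemma \ref{lem:invariant}(1). Fix an admissible $p$, a model $\mc{X}$, and embeddings $\Qbar \subseteq \Qbar_p \subseteq \C_p$. We normalize $|p|=p^{-1}$ and write $\Zb=W(\overline{\mathbb{F}}_p)$. An element of $\Gal(\Qbar_p/\Q_p)$ has \emph{degree} $m \geq 0$ if it induces $x \mapsto x^{p^m}$ on the residue field. The elements of degree $0$ form the inertia group.

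Each residue disc $D \subseteq X(\C_p)$ has a parameter $t$ defined over $\Zb$, which identifies it with $\{|t|<1\}$. The distance $|t(s)-t(s')|$ does not depend on $t$, and inertia acts on $D$ by isometries. The \emph{depth} $\rho(s) \in (0,1]$ of a point $s \in D$ is defined by
\[
p^{-\rho(s)}=\max(|t(s)|,p^{-1}).
\]
It is also independent of $t$. An algebraic point $s$ has at least $1/\rho(s)$ inertia conjugates, since the ramification index of $t(s)$ is at least $1/\rho(s)$.

A residue disc is \emph{cuspidal for $(1,2)$} if it contains a pole of $j_1$ or $j_2$, and similarly for $(3,4)$. It is \emph{cuspidal} if either holds. There are finitely many cuspidal discs. On a disc which contains no pole of $j_a$, we have $|\lambda_a|=|1-\lambda_a|=1$.

\part{Local periods}\label{part:periods}

\section{Conjugate Hodge lines}

\subsection{Transport}
We say $x \in Y(\C_p)$ has \emph{good reduction} if $|x|=|1-x|=1$, equivalently $|j(x)| \leq 1$. Consider the following open subsets of the rigid space $Y^{\mathrm{an}} \times Y^{\mathrm{an}}$ over $\C_p$:
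\begin{align*}
U_0 &= \{(x,x') : |x'-x|<\min(|x|,|1-x|)\},\\
U_m &= \{(x,x') : |x|=|1-x|=1,\ |x'-x^{p^m}|<1\} \qquad (m \geq 1).
\end{align*}
For $x \in Y(\Qbar_p)$ of good reduction, write $\overline{E}_x$ for the special fiber. There is a functorial identification $\mc{H}_x=H^1_{\mathrm{cris}}(\overline{E}_x/\Zb) \otimes \C_p$ \cite[Theorem 2.4]{BO83}. The following facts are standard.

\begin{proposition}\label{prop:transport}
For each $m \geq 0$ there is a horizontal isomorphism $\Psi_m \colon \mathrm{pr}_2^*\mc{H} \to \mathrm{pr}_1^*\mc{H}$ of analytic vector bundles on $U_m$, with the following properties.
\begin{enumerate}
\item The map $\Psi_0$ is parallel transport for $\nabla$.
\item At a point $(x,x') \in U_m(\Qbar_p)$ of good reduction, $\Psi_m$ is induced by the relative Frobenius $F^m \colon \overline{E}_x \to \overline{E}_{x'}$.
\item In the situation of (2), if $\Psi_m$ preserves Hodge lines, then $p^cF^m$ lifts to an isogeny $E_x \to E_{x'}$ for some $c \geq 0$.
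\end{enumerate}
\end{proposition}

\begin{proof}
On the good reduction locus, (1) and (2) express that $\mc{H}$ is the convergent $F$-isocrystal of the Legendre curve over $Y_{\mathbb{F}_p}$ \cite[\S3]{Ogu84}. Part (3) is the Grothendieck--Messing lifting criterion up to isogeny \cite[Theorem 3.15]{BO83}.

It remains to extend $\Psi_0$ to all of $U_0$. Let $G_k$ be the matrix of $\nabla_{d/d\lambda}^k/k!$ in the basis $\omega,\ \lambda(1-\lambda)\nabla_{d/d\lambda}\omega$. The entries of $(\lambda(1-\lambda))^kG_k$ are polynomials of degree at most $k+1$. Their Gauss norms grow subexponentially in $k$, because the isocrystal is convergent. So $\sum_k (x'-x)^kG_k(x)$ converges on every affinoid in $U_0$.
\end{proof}

\subsection{Isogenies}
\begin{lemma}\label{lem:projective}
Let $x,y \in Y(\Qbar_p)$ with $E_x$ isogenous to $E_y$. There is a linear isomorphism $g \colon \mc{H}_x \to \mc{H}_y$ such that
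\[
g\Psi_m(\omega_{\sigma x}) \in \C_p^\times \cdot \Psi_m(\omega_{\sigma y})
\]
for all $m \geq 0$ and all $\sigma$ of degree $m$ with $(x,\sigma x),(y,\sigma y) \in U_m$.
\end{lemma}

\begin{proof}
Either both points have good reduction or neither does. In the first case, choose an isogeny $\phi \colon E_y \to E_x$ and set $g=\phi^*$. The isogeny $\sigma\phi$ reduces to $\overline{\phi}{}^{(p^m)}$, and $\overline{\phi}{}^{(p^m)} \circ F^m=F^m \circ \overline{\phi}$. Hence $g \circ \Psi_m=\Psi_m \circ (\sigma\phi)^*$. The claim follows because $(\sigma\phi)^*$ preserves Hodge lines.

In the second case, only $m=0$ can occur. Let $q$ denote the Tate parameter. We have $q(x)^a=q(y)^b$ for some integers $a,b>0$ \cite{Tat95}. Applying $\sigma$ and dividing gives
\[
a\log\frac{q(\sigma x)}{q(x)}=b\log\frac{q(\sigma y)}{q(y)} .
\]
On the disc $\{x' : (x,x') \in U_0\}$, the function $\log(q(x')/q(x))$ satisfies \eqref{eq:schwarzian}. It is therefore the value of a fixed projective coordinate on $\mathbb{P}(\mc{H}_x)$ at the line spanned by $\Psi_0(\omega_{x'})$. The same holds for $y$. In these coordinates, take $g$ to induce multiplication by $a/b$.
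\end{proof}

\section{Ramified points}

The goal of this section is the following statement.

\begin{proposition}[Clustering]\label{prop:clusters}
For every $k \geq 1$ there exist $r<1$ and $\rho_1>0$ such that every $s \in \mc{D}$ with $\rho(s)<\rho_1$ has at least $k$ distinct inertia conjugates at distance $\leq r$ from $s$.
\end{proposition}

\subsection{Lattices at the generic point}
Consider the open subscheme of $\mc{X}_{\Zb}$ on which $\lambda_1$ and $\lambda_2$ map to $Y$. Cover its special fiber by finitely many connected affine opens $\mc{U}$, each meeting the special fiber and equipped with an \'etale map $t \colon \mc{U} \to \mathbb{A}^1_{\Zb}$. Fix one such chart. Its special fiber is irreducible, and the local ring $\mc{O}_\eta$ at its generic point $\eta$ is a discrete valuation ring with uniformizer $p$. We write $|\cdot|_\eta$ for the associated absolute value.

On $\mc{U}$ we have the free module with connection $\mc{M}=\lambda_1^*\mc{H} \otimes \lambda_2^*\mc{H}$, of rank $4$. Set
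\[
\xi_k \coloneqq \frac{1}{k!}\nabla_{d/dt}^k(\omega \otimes \omega) \in \mc{M}[1/p], \qquad
\Lambda_m \coloneqq \sum_{k<4p^m}\mc{O}_\eta\,\xi_k .
\]

\begin{lemma}\label{lem:lattices}
For all $m \geq 0$, the module $\Lambda_m$ has rank $4$ and
\[
p^2\Lambda_{m+1} \subseteq \Lambda_m \subseteq \mc{O}_\eta\,\xi_0+p\Lambda_{m+1}.
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be an algebraic closure of the residue field of $\eta$, and choose a local embedding $\mc{O}_\eta \to W \coloneqq W(\kappa)$. It is faithfully flat, so we may extend scalars to $W$.

Taylor expansion in $t$ gives a homomorphism $\mc{O}_\eta \to W[[T]]$. For $a=1,2$, the pullback of $E_{\lambda_a}$ has ordinary special fiber. By Serre--Tate theory \cite[\S4]{Kat81}, its de Rham cohomology has a basis $\alpha_a,\beta_a$ over $W[[T]]$ such that $\beta_a$ spans the Hodge line and
\[
\nabla\alpha_a=0, \qquad \nabla\beta_a=\alpha_a\,dL_a, \qquad L_a=\log q_a .
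\]
Here $q_a \in 1+TW[[T]]$ is the Serre--Tate parameter divided by its constant term. Thus, for some $u \in W[[T]]^\times$, the horizontal functionals on $\mc{M} \otimes W[1/p][[T]]$ send $\xi_0$ to the linear combinations of
\begin{equation}\label{eq:solutions}
u, \qquad uL_1, \qquad uL_2, \qquad uL_1L_2 .
\end{equation}
Pairing such a functional with $\xi_k$ at $T=0$ extracts the coefficient of $T^k$ from the corresponding series.

The Wronskian of $1,L_1,L_2,L_1L_2$ equals
\[
-2L_1'^2L_2'^2\,\bigl(\{L_2,T\}-\{L_1,T\}\bigr).
\]
Each $L_a'(0)$ is a unit, by Kodaira--Spencer and because $\lambda_a$ is \'etale at $\eta$. Since $L_a$ is a period, the last factor is the expansion of $Q_{12}/dt^2$, which is a unit by admissibility. As $p \geq 5$, it follows that $1,L_1,L_2,L_1L_2$ reduce to a basis of $\kappa[T]/(T^4)$.

Write $TL_a'=\sum_{i \geq 1}c_iT^i$ with $c_i \in W$. The Cartier operator fixes $d\log q_a$ modulo $p$, so $c_{pi} \equiv c_i^p \pmod p$. Consequently $p^mL_a$ is integral modulo $T^{p^{m+1}}$, and
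\[
p^mL_a \equiv \Bigl(\sum_{0<i<p}\frac{c_i}{i}T^i\Bigr)^{p^m} \pmod{(p,T^{p^{m+1}})}.
\]
Hence the series $u,\ p^muL_1,\ p^muL_2,\ p^{2m}uL_1L_2$ are integral modulo $T^{4p^m}$, and their reductions in $\kappa[T]/(T^{4p^m})$ are linearly independent.

Let $\epsilon_0,\ldots,\epsilon_3$ be the basis dual to \eqref{eq:solutions}. We have shown that $\Lambda_m \otimes W$ has basis
\[
\epsilon_0, \qquad p^{-m}\epsilon_1, \qquad p^{-m}\epsilon_2, \qquad p^{-2m}\epsilon_3 .
\]
Since $\xi_0=u(0)\epsilon_0$, the lemma follows.
\end{proof}

\subsection{Zeros of period relations}
Let $D$ be a residue disc of $\mc{U}$. After subtracting a constant in $\Zb$, we may use $t$ as its parameter. For $0<r<1$, write $|\sum f_it^i|_r=\max_i|f_i|r^i$. This norm is multiplicative. For $f \neq 0$, the largest $i$ attaining the maximum is the number of zeros of $f$ in $|t| \leq r$. Zeros are always counted with multiplicity.

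Let $h \in \mc{O}(\mc{U})[1/p]$ be nonzero, with at most $w$ zeros on the generic fiber. On $D$, it is a power of $p$ times an element of $\Zb[[t]]$ of Weierstrass degree at most $w$. Hence
\begin{align}
r^w|h|_\eta &\leq |h|_r \leq |h|_\eta, \label{eq:gauss}\\
r^w|h|_\eta &\leq |h(s)| \leq |h|_\eta \qquad \text{if } |t(s)|=r \text{ and } r^w>p^{-1}. \label{eq:point}
\end{align}
These bounds are uniform in $D$.

A \emph{period relation} on $D$ is a function $f=\varphi(\xi_0)$, where $\varphi$ is a nonzero horizontal analytic functional on $\mc{M}|_D$. Its divided derivatives are $f^{[k]} \coloneqq f^{(k)}/k!=\varphi(\xi_k)$. We have $f \neq 0$, since the $\xi_k$ span $\mc{M}$ generically.

\begin{lemma}\label{lem:few}
There is a constant $c_1$ such that, for every residue disc $D$ of $\mc{U}$ and every $0<\rho \leq 1$, each period relation on $D$ has at most $c_1/\rho$ zeros in $|t| \leq p^{-\rho}$.
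\end{lemma}

\begin{proof}
In a fixed basis of $\mc{M}$, the coordinates of $\xi_k$ lie in $\mc{O}(\mc{U})[1/p]$. They have poles of order $O(k+1)$ at finitely many fixed points of the projective generic fiber. So there is a constant $c_0$ such that any nonzero determinant $\det(\xi_{k_1},\ldots,\xi_{k_4})$ with all $k_i<4p^m$ has at most $c_0p^m$ zeros. Fix $l \geq 1$ with $2p^{l-1} \geq c_0+4$.

Set $r=p^{-\rho}$, and let $N$ be the number of zeros in $|t| \leq r$ of a period relation $f$. We may assume $N \geq 4p^{l-1}$. Choose $m \geq 0$ with $4p^{m+l-1} \leq N<4p^{m+l}$, and a basis $\xi_{k_1},\ldots,\xi_{k_4}$ of $\Lambda_m$ with $k_i<4p^m$. Let $\Delta$ be its determinant. Lemma \ref{lem:lattices} gives $p^{2l}\xi_N \in \Lambda_m$. By Cramer's rule,
\[
\Delta f^{[N]}=\sum_{i=1}^4\Delta_if^{[k_i]}, \qquad \Delta_i \in \mc{O}(\mc{U})[1/p], \qquad |\Delta_i|_\eta \leq p^{2l}|\Delta|_\eta .
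\]
We have $|f^{[k]}|_r \leq r^{-k}|f|_r$ for all $k$, with equality for $k=N$. Using \eqref{eq:gauss}, we obtain
\[
r^{c_0p^m-N} \leq p^{2l}r^{-4p^m}.
\]
Since $(c_0+4)p^m \leq N/2$, this gives $N\rho \leq 4l$.
\end{proof}

\begin{lemma}\label{lem:many}
For every $m \geq 0$ there exist $r_m<1$ and $\varepsilon_m>0$ with the following property. Let $f$ be a period relation on a residue disc of $\mc{U}$, and let $s$ be a zero of $f$ with $\rho(s)<\varepsilon_m$. Then $f$ has at least $4p^m$ zeros at distance $\leq r_m$ from $s$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lattices}, for each $k<4p^m$ we can write
\[
\xi_k=b_k\xi_0+p\sum_{i<4p^{m+1}}b_{ki}\,\xi_i, \qquad b_k,b_{ki} \in \mc{O}_\eta .
\]
Apply \eqref{eq:point} to numerators and denominators of these finitely many coefficients. If $\varepsilon_m$ is small enough, they are all regular at $s$, with absolute value at most $p^{1/3}$ there. Since $f(s)=0$, we get
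\[
\max_{k<4p^m}|f^{[k]}(s)| \leq p^{-2/3}\max_{i<4p^{m+1}}|f^{[i]}(s)| .
\]
Define $r_m$ by $r_m^{4p^{m+1}}=p^{-1/3}$. The right-hand side is at most $p^{-1/3}\max_{i \geq 0}|f^{[i]}(s)|r_m^i$. This last maximum is nonzero, so it is attained only at indices $i \geq 4p^m$.
\end{proof}

\subsection{Cuspidal discs}
\begin{lemma}\label{lem:cusp}
Let $D$ be a cuspidal disc, and let $k \geq 1$ and $\varepsilon>0$. There exists $r<1$ such that all but finitely many $s \in \mc{D} \cap D$ have $\rho(s)<\varepsilon$ and have at least $k$ inertia conjugates in one closed disc of radius $r$.
\end{lemma}

\begin{proof}
We may assume that $\mc{D} \cap D$ is infinite. Say $D$ is cuspidal for $(1,2)$; the argument for $(3,4)$ is the same. By admissibility, $D$ contains a single point of $X \setminus S$, and we may choose $t$ to vanish there. Potentially good reduction is invariant under isogeny, so both $j_1$ and $j_2$ have a pole at this point. Their Tate parameters are $q_a \in t^{e_a}\Zb[[t]]^\times$ with $e_a \geq 1$. The series
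\[
u=q_1^{e_2}/q_2^{e_1} \in \Zb[[t]]^\times
\]
is nonconstant, since otherwise $Q_{12}$ would vanish on $D$.

For $s \in \mc{D} \cap D$, we have $q_1(s)^a=q_2(s)^b$ with $a,b>0$. Comparing absolute values gives $ae_1=be_2$, so $\zeta=u(s)$ is a root of unity. Each value of $u$ is taken finitely often, and the prime-to-$p$ part of $\zeta$ is determined by $u(0)$. So the $p$-part of the order of $\zeta$ tends to infinity as $s$ runs through $\mc{D} \cap D$. It follows that $|t(s)| \geq |\zeta-u(0)| \to 1$. It also follows that $u-u(0)$ is nonzero modulo $p$; let $w$ be its Weierstrass degree.

Choose $l \geq 1$ with $p^l \geq kw$, and let $R<1$ be the diameter of $\mu_{p^l}$. For all but finitely many $s$, every element of $\zeta\mu_{p^l}$ is an inertia conjugate of $\zeta$. Thus at least $p^l$ conjugates of $s$ satisfy $|u-\zeta| \leq R$. By Weierstrass preparation, $u-\zeta$ is a unit times $\prod_{i=1}^w(t-t_i)$. Each of these conjugates is therefore within $R^{1/w}$ of some $t_i$. Take $r=R^{1/w}$.
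\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clusters}]
Inertia acts by isometries, so it is enough to find $k$ conjugates of $s$ in any one closed disc of radius $r$. Lemma \ref{lem:cusp} treats the discs which are cuspidal for $(1,2)$. We may thus assume that $s$ lies in a residue disc $D$ of one of the finitely many charts $\mc{U}$.

Take $g$ from Lemma \ref{lem:projective} for $x=\lambda_1(s)$ and $y=\lambda_2(s)$, and extend it horizontally over $D$ using $\Psi_0$. Then $f=\langle g\,\lambda_1^*\omega,\lambda_2^*\omega\rangle$ is a period relation, and it vanishes at every inertia conjugate of $s$.

Choose $m$ with $4p^m \geq kc_1$. Suppose $\rho=\rho(s)$ is so small that $\rho<\min(\varepsilon_m,1)$ and $p^{-\rho}>r_m$. The closed discs of radius $r_m$ around the conjugates of $s$ lie in $|t| \leq p^{-\rho}$, and any two are equal or disjoint. Each contains at least $4p^m$ zeros of $f$, by Lemma \ref{lem:many}. By Lemma \ref{lem:few}, there are at most $c_1/(4p^m\rho) \leq 1/(k\rho)$ of these discs. Since $s$ has at least $1/\rho$ conjugates, one disc contains at least $k$ of them.
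\end{proof}

\part{Main theorems}\label{part:main}

\section{Limits}\label{sec:limits}

\subsection{Bounded families}
Fix a nonprincipal ultrafilter on the positive integers. The phrase \emph{for almost all $\nu$} means for a set of $\nu$ in this ultrafilter. Let $\Omega \supseteq \C_p$ be the corresponding ultrapower of $\C_p$, regarded as an abstract field.

\begin{definition}
Let $I$ be a finite set containing $0$, and let $m_i \geq 0$ for $i \in I$ be integers with $m_0=0$. A \emph{bounded family} consists of distinct points $s_1,s_2,\ldots \in \mc{D}$ and elements $\sigma_{\nu,i} \in \Gal(\Qbar_p/\Q_p)$ of degree $m_i$, with $\sigma_{\nu,0}=1$, satisfying the following condition. The points
\[
P_\nu=\bigl(\lambda_a(\sigma_{\nu,i}s_\nu)\bigr)_{1 \leq a \leq 4,\ i \in I}
\]
lie in one affinoid open $\mc{T} \subseteq (Y^{\mathrm{an}})^{\{1,\ldots,4\} \times I}$, on which the coordinates satisfy $(\lambda_{a,0},\lambda_{a,i}) \in U_{m_i}$ for all $a$ and $i$.
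\end{definition}

Given a bounded family, let $j_{a,i} \in \Omega$ be the class of the sequence $(j_a(\sigma_{\nu,i}s_\nu))_\nu$. This sequence takes each value finitely often, since $j_a$ has finite fibers and an algebraic point has finitely many conjugates. Hence $j_{a,i}$ is transcendental over $\C_p$. So $(j_{1,i},\ldots,j_{4,i})$ is a generic point over $\C_p$ of some conjugate of $C$. In particular, its four coordinates are pairwise non-isogenous, and each is algebraic over the field generated by any other and $\C_p$.

Two indices $i,i' \in I$ are \emph{linked} if $j_{1,i}$ and $j_{1,i'}$ are algebraically dependent over $\C_p$. This is an equivalence relation. If some $j_{a,i}$ is isogenous to some $j_{b,i'}$, then $i$ and $i'$ are linked.

\begin{definition}
For nonempty $J \subseteq I$, let $\Gamma_J$ be the following graph. Its vertices are the isogeny classes $[j_{a,i}]$ for $1 \leq a \leq 4$ and $i \in J$. For each $i \in J$, it has an edge from $[j_{1,i}]$ to $[j_{2,i}]$ and an edge from $[j_{3,i}]$ to $[j_{4,i}]$. Let $\Gamma_J^{12}$ (resp.\ $\Gamma_J^{34}$) consist of the edges of the first (resp.\ second) kind and their endpoints. The \emph{rank} of a graph is its number of vertices minus its number of connected components.
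\end{definition}

These graphs have no loops and no isolated vertices.

\subsection{Rank inequality}
\begin{proposition}\label{prop:rank}
If $J \subseteq I$ meets exactly $d \geq 1$ linking classes, then
\[
\rk\Gamma_J \leq d+5, \qquad \rk\Gamma_J^{12} \leq d+2, \qquad \rk\Gamma_J^{34} \leq d+2 .
\]
\end{proposition}

\begin{proof}
Let $A \subseteq \Omega$ be the image of the evaluation map $\mc{O}(\mc{T}) \to \Omega$ given by $h \mapsto (h(P_\nu))_\nu$. It is an affinoid algebra and an integral domain, and it contains all the $j_{a,i}$. The kernel is finitely generated, so $P_\nu \in \Spec A$ for almost all $\nu$. These points are Zariski dense by the definition of $A$.

For each $a$, the vectors $\Psi_{m_i}(\lambda_{a,i}^*\omega)$ with $i \in I$ define an $I$-tuple of lines in the free $A$-module $\lambda_{a,0}^*\mc{H}$. By Lemma \ref{lem:projective}, the tuples for $a=1$ and $a=2$ are projectively equivalent at each $P_\nu$. The locus in $\Spec A$ where they are geometrically projectively equivalent is constructible, by Chevalley's theorem. It therefore contains the generic point. The same holds for $a=3,4$.

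Choose a regular closed point of $\Spec A$. Completion at that point embeds $A$ in a ring $R=\C_p[[x_1,\ldots,x_r]]$. Choose a horizontal basis of each $\lambda_{a,0}^*\mc{H}$ over $R$, and let $z_{a,i} \in \Frac R$ be the coordinate of the $i$-th line in this basis. Since $\Psi_{m_i}$ is horizontal, $z_{a,i}$ is a period of $j_{a,i}$. By the previous paragraph, there are $g,g' \in \PGL_2(\overline{\Frac R})$ with
\begin{equation}\label{eq:gg}
z_{2,i}=gz_{1,i}, \qquad z_{4,i}=g'z_{3,i} \qquad \text{for all } i \in I .
\end{equation}

Suppose $\Gamma_J$ has $N$ vertices and $c$ components. Let $F$ be the field generated over $\C_p$ by the $j_{a,i}$ and $z_{a,i}$ with $i \in J$. Theorem \ref{thm:AS}, applied to one representative of each vertex, gives $\trdeg_{\C_p}F \geq N+1$.

On the other hand, the $j_{a,i}$ contribute at most $d$ to this transcendence degree. Periods belonging to the same vertex differ by $\PGL_2(\C_p)$, and periods along an edge are related by \eqref{eq:gg}. So all the periods lie in the field generated by $g$, $g'$ and one period from each component. This gives $N+1 \leq d+6+c$, which is the first inequality. For $\Gamma_J^{12}$ or $\Gamma_J^{34}$, only one of $g,g'$ is needed, and $6$ is replaced by $3$.
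\end{proof}

\begin{corollary}\label{cor:bound}
A bounded family has at most five linking classes. If the points $\sigma_{\nu,i}s_\nu$ for $i \in I$ are pairwise distinct for every $\nu$, then $|I| \leq B$.
\end{corollary}

\begin{proof}
If $J$ consisted of six pairwise unlinked indices, then $\Gamma_J$ would be a union of $12$ disjoint edges. This contradicts $\rk\Gamma_J \leq 11$.

If $J$ is a single linking class, then $\rk\Gamma_J^{12} \leq 3$. So the list of sizes of its components is one of
\begin{equation}\label{eq:shapes}
(2), \quad (3), \quad (4), \quad (2,2), \quad (2,3), \quad (2,2,2).
\end{equation}
In each case, the ordered pair $([j_{1,i}],[j_{2,i}])$ takes at most $12$ values for $i \in J$. It therefore takes at most $60$ values for $i \in I$. If $i$ and $i'$ give the same value, then $\Theta(\sigma_{\nu,i}s_\nu)=\Theta(\sigma_{\nu,i'}s_\nu)$ for almost all $\nu$, by Lemma \ref{lem:invariant}(2). So, for almost all $\nu$, the points $\sigma_{\nu,i}s_\nu$ lie in at most $60$ fibers of $\Theta$. The bound follows from \eqref{eq:B}.
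\end{proof}

\section{Local main theorem}

\subsection{Statement}
\begin{theorem}\label{thm:local}
Let $p$ be an admissible prime, and fix any embedding $\Qbar \subseteq \Qbar_p$.
\begin{enumerate}
\item All but finitely many $s \in \mc{D}$ satisfy $[\Q_p(s):\Q_p] \leq B$.
\item Suppose $\mc{D}$ is infinite, and let $\sigma \in \Gal(\Qbar_p/\Q_p)$ have degree $1$. Then $\sigma^{24}C'$ is isogenous to $C'$ for every Galois conjugate $C'$ of $C$.
\end{enumerate}
\end{theorem}

\subsection{Local degrees}
\begin{lemma}\label{lem:depth}
There is a rational number $0<\rho_0 \leq 1$ such that $\rho(s) \geq \rho_0$ for all $s \in \mc{D}$. Only finitely many points of $\mc{D}$ lie in cuspidal discs.
\end{lemma}

\begin{proof}
Suppose $s_\nu \in \mc{D}$ are distinct and $\rho(s_\nu) \to 0$. Apply Proposition \ref{prop:clusters} with $k=B+1$, taking $r \in p^\Q$. For large $\nu$, we obtain inertia elements $\sigma_{\nu,0}=1,\sigma_{\nu,1},\ldots,\sigma_{\nu,B}$ such that the points $\sigma_{\nu,i}s_\nu$ are distinct and lie within distance $r$ of $s_\nu$.

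Both $|\lambda_a(s_\nu)|$ and $|1-\lambda_a(s_\nu)|$ tend to $1$. Indeed, they equal $1$ outside the cuspidal discs, and on a cuspidal disc they are fixed integer powers of $|t(s_\nu)|$ for a parameter $t$ vanishing at the cusp. Moreover, on every residue disc one of $\lambda_a^{\pm1}$ lies in $\Zb[[t]]$, and so does not increase distances. Hence, for large $\nu$, the point $P_\nu$ lies in the affinoid defined by
\[
p^{-1} \leq |\lambda_{a,0}|,\,|1-\lambda_{a,0}| \leq p, \qquad
|\lambda_{a,i}-\lambda_{a,0}| \leq r^{1/2}\min(|\lambda_{a,0}|,|1-\lambda_{a,0}|).
\]
This is a bounded family with all $m_i=0$, and it contradicts Corollary \ref{cor:bound}. The second assertion follows from the first and Lemma \ref{lem:cusp}.
\end{proof}

Let $s \in \mc{D}$ lie outside the cuspidal discs. Then $\lambda_a(s)$ is within $p^{-\rho_0}$ of an element of $\Zb$. So every $\tau$ of degree $m$ satisfies
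\begin{equation}\label{eq:tube}
|\lambda_a(s)|=|1-\lambda_a(s)|=1, \qquad |\lambda_a(\tau s)-\lambda_a(s)^{p^m}| \leq p^{-\rho_0}.
\end{equation}
Thus any sequence of distinct such points, together with Galois elements of fixed degrees $m_i$, is a bounded family.

\begin{proof}[Proof of Theorem \ref{thm:local}(1)]
Suppose $[\Q_p(s):\Q_p]>B$, and let $f$ be the residue degree. Then $s$ has $B+1$ distinct conjugates, including itself, of the form $\tau s$ with $\tau$ of degree at most $B$. Indeed, if $f>B$ we take one $\tau$ of each degree $0,\ldots,B$. If $f \leq B$, every conjugate is obtained from an element of degree less than $f$.

If there were infinitely many such $s \in \mc{D}$, we could pass to a sequence outside the cuspidal discs along which these $B+1$ degrees are constant. By \eqref{eq:tube}, this would contradict Corollary \ref{cor:bound}.
\end{proof}

\subsection{Frobenius}
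\begin{proof}[Proof of Theorem \ref{thm:local}(2)]
Since $\mc{D}$ is infinite and Galois stable, infinitely many of its points map to $C'$. Choose distinct such points $s_\nu$ outside the cuspidal discs. For $i \in \Z$, let $j_{a,i} \in \Omega$ be the class of $(j_a(\sigma^is_\nu))_\nu$.

The automorphism $\sigma$ of $\C_p$ acts on $\Omega$ and sends $j_{a,i}$ to $j_{a,i+1}$. So isogeny and linking are both invariant under shifting $i$. By \eqref{eq:tube}, the elements $\sigma^0,\ldots,\sigma^k$ define a bounded family for each $k$. Hence Proposition \ref{prop:rank} applies to every finite subset of $\Z$. Its bounds pass to infinite subsets, because a graph of bounded rank without isolated vertices has boundedly many vertices. By Corollary \ref{cor:bound}, the linking classes are the cosets of $m\Z$ for some $1 \leq m \leq 5$.

It is enough to prove that $j_{a,24}$ is isogenous to $j_{a,0}$ for all $a$. Indeed, this gives fixed integers $M_a$ with $\Phi_{M_a}(j_a(s_\nu),j_a(\sigma^{24}s_\nu))=0$ for almost all $\nu$.

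\emph{Case $m \in \{1,2\}$:} The graphs $\Gamma_{m\Z}^{12}$ and $\Gamma_{m\Z}^{34}$ have rank at most $3$, so their component sizes appear in \eqref{eq:shapes}. The element $\sigma^m$ permutes the vertices of each graph and preserves the partition into components. Any such permutation has order dividing $12$. Thus $j_{a,12m}$ is isogenous to $j_{a,0}$, and $12m \mid 24$.

\emph{Case $m \in \{3,4\}$:} The graph $\Gamma_\Z^{12}$ is a disjoint union of $m$ copies of $\Gamma_{m\Z}^{12}$. Hence $m\rk\Gamma_{m\Z}^{12} \leq m+2$, so $\Gamma_{m\Z}^{12}$ has rank $1$ and only two vertices. The same holds for $\Gamma_{m\Z}^{34}$. Thus $j_{a,2m}$ is isogenous to $j_{a,0}$, and $2m \mid 24$.

\emph{Case $m=5$:} We show that this does not occur. Take $I=\{0,\ldots,5\}$ and $J=\{0,\ldots,4\}$, and use the notation from the proof of Proposition \ref{prop:rank}.

The graph $\Gamma_J$ consists of $10$ disjoint edges. By Theorem \ref{thm:AS}, the periods $z_{a,i}$ with $i \in J$ generate a field of transcendence degree at least $21-5=16$. By \eqref{eq:gg}, it follows that
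\[
\bigl(g,\ g',\ (z_{1,i},z_{3,i})_{i \in J}\bigr)
\]
is a generic point of $\PGL_2^2 \times (\mathbb{P}^1)^{10}$ over $\C_p$.

We also have $\rk\Gamma_I \leq 10=\rk\Gamma_J$. So the edge from $[j_{1,5}]$ to $[j_{2,5}]$ joins two vertices in one component of $\Gamma_J$. The index $5$ is linked to no element of $J$ except $0$. Hence
\[
([j_{1,5}],[j_{2,5}])=([j_{a,0}],[j_{b,0}]) \quad \text{for some } (a,b) \in \{(1,2),(2,1),(3,4),(4,3)\}.
\]
Write $z_{1,5}=cz_{a,0}$ and $z_{2,5}=c'z_{b,0}$ with $c,c' \in \PGL_2(\C_p)$. We have $z_{b,0}=hz_{a,0}$, where $h$ is $g$, $g^{-1}$, $g'$ or $g'^{-1}$ in the four respective cases.

Since $z_{a,0}$ is transcendental over $\C_p(g,g')$, the relation $z_{2,5}=gz_{1,5}$ gives $c'h=gc$. By genericity, this is an identity on $\PGL_2^2$. Specializing to $g=g'=1$ gives $c'=c$, so $h=c^{-1}gc$ identically. The right-hand side is independent of $g'$ and is a homomorphism in $g$. This forces $h=g$, and then $c=1$. We conclude that
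\[
[j_{1,5}]=[j_{1,0}], \qquad [j_{2,5}]=[j_{2,0}], \qquad z_{1,5}=z_{1,0}.
\]

Put $E_\nu=E_{\lambda_1(s_\nu)}$. The first two equalities and Lemma \ref{lem:invariant}(2) give, for almost all $\nu$, an isogeny $E_\nu \to \sigma^5E_\nu$ of degree dividing $M_0$. This degree is prime to $p$. The third equality says that two lines in $\lambda_{1,0}^*\mc{H}$ coincide over $A$. So $\Psi_5$ preserves the Hodge lines of $\sigma^5E_\nu$ and $E_\nu$ for almost all $\nu$. Proposition \ref{prop:transport}(3) then gives a second isogeny $E_\nu \to \sigma^5E_\nu$, whose degree is an odd power of $p$.

The ratio of the two degrees is not a square, so $E_\nu$ has complex multiplication. Thus $C'_{\{1,2\}}$ contains infinitely many pairs of singular moduli. This contradicts Andr\'e's theorem \cite{And98}, since that curve is neither modular nor parallel to an axis.
\end{proof}

\section{Local-to-global}\label{sec:global}

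\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $B$ from \eqref{eq:B}, and let $p$ be admissible. Remove from $\mc{D}$ the $\Gal(\Qbar/\Q)$-orbits of the finitely many exceptions in Theorem \ref{thm:local}(1). Every remaining point $s$ has local degree at most $B$ at all places above $p$. Each doubly isogenous $x \in C(\Qbar)$ is the image of some $s \in \mc{D}$, and $\Q(x) \subseteq \Q(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(1) The group $G_C$ acts faithfully on the set of isogeny classes of conjugates of $C$. Let $\gamma \in G_C$. By the Chebotarev density theorem, there are an admissible prime $p$ and an embedding $\Qbar \subseteq \Qbar_p$ such that $\gamma$ is induced by an element $\sigma$ of degree $1$. If $C$ has infinitely many doubly isogenous points, Theorem \ref{thm:local}(2) gives $\gamma^{24}=1$. Since $\gamma$ was arbitrary, this contradicts the hypothesis.

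(2) Every coordinate projection of $C$ is nondegenerate, and the maps $C \to C_I$ have finite fibers. A point of $C$ on a special subvariety of codimension at least $2$ is algebraic, and it satisfies two independent defining conditions. If these involve at most three coordinates, the point projects to a special subvariety of codimension at least $2$ in some $Y(1)^I$ with $|I|=3$. There are finitely many such points by \cite[Theorem 1.1]{Pap26}.

Otherwise, after ordering the coordinates, the point projects to a doubly isogenous point of some $C_I$ with $|I|=4$. The group $G_{C_I}$ does not depend on this ordering, so part (1) applies.
\end{proof}

\begin{proof}[Verification of Example \ref{ex:family}]
Isogenous functions have the same poles, so the curve $C$ of the example is nondegenerate. It is defined over $K$. We show that $K_{C_I}=K$ whenever $|I| \geq 2$.

Suppose $\tau C_I$ is isogenous to $C_I$. Then there is a smooth projective curve with nonconstant maps $x,x'$ to $X_0$, such that $f_a(x)+c$ and $f_a(x')+\tau c$ are isogenous for all $a \in I$. Pick distinct $a,b \in I$, and specialize at a pole of $f_a(x)$, which is also a pole of $f_a(x')$. We find that $\beta+c$ and $\beta'+\tau c$ are isogenous for some $\beta,\beta' \in \Qbar$ which are integral above $\ell$. Hence $c$ and $\tau c$ are non-integral at the same places above $\ell$.

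Let $\widetilde{K}$ be the normal closure of $K$. The group $\Gal(\widetilde{K}/\Q)$ acts freely on the primes above $\ell$, and those at which $c$ is non-integral form one orbit of $\Gal(\widetilde{K}/K)$. Since $\tau$ preserves this orbit, it fixes $K$.
\end{proof}

\begin{thebibliography}{Ogu84}

\bibitem[And98]{And98} Y. Andr\'e, \emph{Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, J. Reine Angew. Math. 505 (1998), 203--208.

\bibitem[AEF]{AEF} V. Aslanyan, S. Eterovi\'c, and G. Fowler, \emph{Modular Zilber--Pink for geometrically generic varieties}, arXiv:2509.03160.

\bibitem[BO83]{BO83} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983), 159--199.

\bibitem[Bui00]{Bui00} A. Buium, \emph{Differential modular forms}, J. Reine Angew. Math. 520 (2000), 95--167.

\bibitem[BP]{BP} A. Buium and B. Poonen, \emph{Relations among modular points on elliptic curves}, arXiv:0706.0566.

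\bibitem[Col87]{Col87} R. Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. 54 (1987), 615--640.

\bibitem[DO]{DO} C. Daw and M. Orr, \emph{Zilber--Pink in a product of modular curves assuming multiplicative degeneration}, arXiv:2208.06338.

\bibitem[DOP]{DOP} C. Daw, M. Orr, and G. Papas, \emph{Some new cases of Zilber--Pink in $Y(1)^3$}, arXiv:2510.09603.

\bibitem[Dog]{Dog} N. Dogra, \emph{$p$-adic approaches to unlikely intersections}, arXiv:2504.10611.

\bibitem[DP]{DP} N. Dogra and S. Pandit, \emph{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem[DR80]{DR80} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980), 559--577.

\bibitem[Gen26]{Gen26} \emph{Generic Zilber--Pink for Shimura varieties}, arXiv:2612.22702.

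\bibitem[HP12]{HP12} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012), 1--27.

\bibitem[HP16]{HP16} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

\bibitem[Kat81]{Kat81} N. Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981, 138--202.

\bibitem[LV20]{LV20} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020), 893--999.

\bibitem[Ogu84]{Ogu84} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II: Convergent isocrystals}, Duke Math. J. 51 (1984), 765--850.

\bibitem[OAI]{OAI} OpenAI, \emph{Elliptic squares and Zilber--Pink for curves in $\mc{A}_2$}, preprint, September 2026, github.com/openai/math.

\bibitem[Pap26]{Pap26} G. Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

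\bibitem[Pil11]{Pil11} J. Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\C^n$}, Ann. of Math. 173 (2011), 1779--1840.

\bibitem[Pil17]{Pil17} J. Pila, \emph{On a modular Fermat equation}, Comment. Math. Helv. 92 (2017), 85--103.

\bibitem[PS21]{PS21} J. Pila and T. Scanlon, \emph{Effective transcendental Zilber--Pink for variations of Hodge structures}, preprint, 2021.

\bibitem[PT16]{PT16} J. Pila and J. Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. 165 (2016), 2587--2605.

\bibitem[Pin05]{Pin05} R. Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem[Tat95]{Tat95} J. Tate, \emph{A review of non-Archimedean elliptic functions}, in Elliptic curves, modular forms, and Fermat's last theorem, International Press, 1995, 162--184.

\bibitem[Zil02]{Zil02} B. Zilber, \emph{Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002), 27--44.

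\end{thebibliography}

\end{document}
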